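\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ter}[thm]{Terminology}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\VF}{\textup{VF}}
\newcommand{\RV}{\textup{RV}}
\newcommand{\RES}{\textup{RES}}
\newcommand{\Var}{\textup{Var}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\kk}{\Bbbk}
\newcommand{\LL}{\mathbb L}
\newcommand{\UU}{\mathbb U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathscr M}
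\newcommand{\K}{\mathbf K}
\newcommand{\Keq}{\mathbf K^{\mathrm{eq}}}
\newcommand{\Id}{\mathbf I_{\mathrm{disc}}}
\newcommand{\sub}{\subseteq}
\newcommand{\fun}{\longrightarrow}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\vrv}{vrv}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\eu}{eu}

\begin{document}

\title[Motivic volume of imaginaries]{Motivic volume and Euler characteristic of imaginaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the two Hrushovski--Kazhdan motivic volumes to all interpretable sets in algebraically closed valued fields of equicharacteristic zero. Together they identify the Grothendieck ring of interpretable sets, modulo the triviality of disc bundles, with the square of the localized Grothendieck ring of varieties. As the main application, such a field with all its imaginaries carries exactly two integer-valued Euler characteristics that satisfy the Fubini theorem. In particular, its Grothendieck ring is not zero. We also express the volume of a bounded set of lattices through the value at infinity of a zeta function.
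\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The integration theory of Hrushovski and Kazhdan \cite{HK} describes the additive invariants of semialgebraic sets over a valued field of equicharacteristic zero. Many natural objects over such a field are only quotients of semialgebraic sets by definable equivalence relations: spaces of discs, spaces of lattices, coset spaces of definable groups. These \emph{interpretable} sets were classified by Haskell, Hrushovski and Macpherson \cite{HHM}. Adding them to a structure creates new bijections, and these might destroy every additive invariant. Such a collapse does occur for the $p$-adic numbers, even before quotients are added \cite{CH}. For $o$-minimal structures, Kamenkovich and Peterzil \cite{KP} showed that the Euler characteristic extends to interpretable sets. To our knowledge the corresponding problem for algebraically closed valued fields has been open, including the question whether the Grothendieck ring of interpretable sets is nonzero. The goal of this paper is to solve it in equicharacteristic zero, at the level of classes of varieties.

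Let us describe the results, taking for concreteness the parameter field $K=\C((t))$. Write $\OO$ for the valuation ring of a large algebraically closed valued extension $\VF$ of $K$, $\mm$ for its maximal ideal, and $\Gamma$ for its value group. Let $\M=\K^{\hat\mu}\Var_\C[\LL^{-1}]$ be the equivariant Grothendieck ring of varieties with the class $\LL$ of the line inverted. There are two ring homomorphisms
\[
\Vol_b,\ \Vol_g:\K\VF\fun\M
\]
on the Grothendieck ring of definable subsets of powers of $\VF$. They correspond to the two Euler characteristics $\chi_b$, $\chi_g$ of $\Gamma$. The first is the usual motivic volume.

Let $\Keq$ be the Grothendieck ring of interpretable sets. A \emph{disc bundle} over an interpretable set $Y$ is an interpretable subset $X\sub Y\times\VF$ whose fibers are all closed discs, or all open discs. Let $\Id\sub\Keq$ be the ideal generated by the elements $[X]-[\OO][Y]$ in the first case and $[X]-[\mm][Y]$ in the second. The main result (Theorems~\ref{ext} and~\ref{iso}) is that both volumes extend to $\Keq$ and induce an isomorphism
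\begin{equation}\label{intro:iso}
(\Vol_b,\Vol_g):\Keq/\Id\xrightarrow{\ \sim\ }\M\times\M.
\end{equation}
Nothing is inverted on the left. The inverse of $\LL$ is the class of an actual interpretable set, namely $\mm/t\OO$. We do not determine $\Keq$ itself.

The construction has two steps. First we allow coordinates in $\Gamma$. A subset of $\VF^n\times\Gamma^m$ can be integrated in either order, and the agreement of the two answers gives invariance under all definable bijections. This agreement is a form of the tropical Fubini theorem of Nicaise and Payne \cite{NP}; see also \cite[\S~5.1]{FY}. Next we cover an arbitrary interpretable set by subsets of $\VF^n\times\Gamma^m$, using towers of disc bundles, and divide by the volume of the fibers. The first step is needed because the obvious coverings, such as $\VF^\times\fun\Gamma$ or the map from bases to lattices, have fibers of Euler characteristic zero.

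Dividing by the measure of an equivalence class is the device by which Hrushovski, Martin and Rideau \cite{HMR} count classes over the $p$-adic numbers. Our comparison of two coverings through their fiber product is the argument used to define the class of a quotient stack, as in \cite{Ek}. For sets in $\VF$ over an algebraically closed base, the kernel of $\Vol_b$ was studied by Nicaise \cite{Ni}.

We then prove a Fubini theorem for arbitrary maps of interpretable sets (Theorem~\ref{fubini}). Following \cite{KS}, an Euler characteristic $\chi$ is called \emph{strong} if $\chi(Y)=r\chi(Z)$ whenever all the fibers of a definable map $Y\fun Z$ have Euler characteristic $r$.

\begin{thm*}
On the interpretable sets of an algebraically closed nontrivially valued field of equicharacteristic zero, there are exactly two strong Euler characteristics with values in $\Z$. Both are definable in families.
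\end{thm*}

The version with values in any ring is Theorem~\ref{strong}. It makes counting arguments available for imaginaries. For instance, no interpretable set is in definable bijection with itself minus a point, and Cauchy's theorem holds for interpretable groups. The hypothesis on the residue characteristic cannot be dropped from this theorem (Remark~\ref{charp}).

The paper is arranged as follows. In \S~\ref{tech} we fix notation and construct the coverings. In \S~\ref{hk} we state what is needed from \cite{HK}. Coordinates in $\Gamma$ are treated in \S~\ref{mixed}, and the isomorphism (\ref{intro:iso}) is established in \S~\ref{integ}. Euler characteristics are the subject of \S~\ref{euler}. In \S~\ref{zeta}, using a limit formula of Forey and Yin \cite{FY}, we recover the volume of a bounded set of lattices from its points over the fields $\C((t^{1/m}))$.

\section{Technicalities}\label{tech}

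\subsection{Setting and notation}

We work in a sufficiently saturated algebraically closed valued field $\UU$ of equicharacteristic zero. Fix a small subfield $K$ on which the valuation is nontrivial. Unless stated otherwise, ``definable'' means definable over $K$.

\begin{nota}
The field, its residue field and its value group are $\VF$, $\kk$ and $\Gamma$. Put $\RV=\VF^\times/(1+\mm)$, with the natural maps $\rv:\VF^\times\fun\RV$ and $\vrv:\RV\fun\Gamma$, and set $\rv(0)=\infty$. For $\Delta\sub\Gamma^l$ put $\Delta^\sharp=\vrv^{-1}(\Delta)\sub\RV^l$. The definable elements of $\Gamma$ form the elementary substructure $\Gamma_0=\Q\otimes\val(K^\times)$.

For $\gamma\in\Gamma$ let $\OO_\gamma=\{x:\val x\geq\gamma\}$ and $\mm_\gamma=\{x:\val x>\gamma\}$. Their cosets are the \emph{closed} and \emph{open discs} of radius $\gamma$. Neither a point nor $\VF$ counts as a disc. Fibers of maps are denoted by subscripts.
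\end{nota}

\begin{ter}
An \emph{interpretable} set is a definable set in $\UU^{\mathrm{eq}}$. A \emph{mixed} set is a definable subset of some $\VF^n\times\Gamma^m$. An \emph{isomorphism} is a definable bijection. The ring $\Keq$ is generated by the isomorphism classes of interpretable sets, with disjoint union as sum and cartesian product as product.
\end{ter}

We use the following standard consequences of quantifier elimination; see \cite[\S~2.1]{HHM} and \cite[\S~3]{HK}.
\begin{itemize}
\item[(Q1)] Membership of $(x,\gamma)$ in a mixed set depends only on $\gamma$ and on $\val F_i(x)\in\Gamma\cup\{\infty\}$, for finitely many polynomials $F_i$ over $K$.
\item[(Q2)] The same holds for definable subsets of $\VF^n\times\RV^N\times\Gamma^m$, with $\rv F_i(x)$ in place of $\val F_i(x)$ and with the $\RV$-coordinates included among the data.
\item[(Q3)] The sorts $\kk$ and $\Gamma$ are stably embedded, as a pure field and a pure ordered group. Every subset of $\kk^n\times\Gamma^m$ definable with parameters is a finite union of products of a definable subset of $\kk^n$ and one of $\Gamma^m$.
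\end{itemize}

\subsection{Euler calculus in the value group}

There are two additive, multiplicative, integer-valued invariants $\chi_b$, $\chi_g$ of definable sets in $\Gamma$; see \cite[\S~9]{HK} and \cite{KF}. The first equals $1$ on every nonempty closed convex polyhedron. The second equals $(-1)^d$ on every relatively open convex polyhedron of dimension $d$. Thus
\begin{equation}\label{half}
\chi_b((0,\infty))=0,\quad\chi_b([0,\infty))=1,\quad\chi_g((0,\infty))=-1,\quad\chi_g([0,\infty))=0.
\end{equation}
Throughout, $*$ stands for either $b$ or $g$.

A function $\phi$ from $\Gamma^m$, or from $\Gamma_0^m$, to an abelian group is \emph{constructible} if it has finitely many values and definable level sets. We then put $\int\phi\,d\chi_*=\sum_a\chi_*(\phi^{-1}(a))\,a$. For definable $P\sub\Gamma^l\times\Gamma^m$, the function $\gamma\mapsto\chi_*(P_\gamma)$ is constructible and
\begin{equation}\label{gfub}
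\chi_*(P)=\int\chi_*(P_\gamma)\,d\chi_*(\gamma).
\end{equation}
Indeed, the indicator functions of either kind of polyhedra span all integer-valued constructible functions, and the image and the nonempty fibers of such a polyhedron under a projection are of the same kind.

By \cite{KF}, the Grothendieck ring of definable sets in $\Gamma$ is
\begin{equation}\label{kgamma}
\Z[e]/(e^2-e),\qquad e=-[(0,\infty)].
\end{equation}

\subsection{Of discs, towers, and lattices}

\begin{defn}
A map of interpretable sets $X\fun Y$ is a \emph{closed} (respectively, \emph{open}) \emph{disc bundle} if $X$ is isomorphic over $Y$ to a subset of $Y\times\VF$ all of whose fibers are closed (respectively, open) discs. A \emph{tower of type $(p,q)$} is a composition, in any order, of $p$ closed and $q$ open disc bundles. A \emph{chart} of $Y$ is a tower $X\fun Y$ such that $X$ is isomorphic to a mixed set.
\end{defn}

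Towers are surjective and are preserved by pullbacks. A tower over a mixed set is isomorphic to a mixed set. Charts restrict to subsets, and a product of charts is a chart.

A \emph{lattice} in $\VF^n$ is an $\OO$-submodule generated by a basis of $\VF^n$.

\begin{lem}\label{coset}
Let $(\Lambda_y)_{y\in Y}$ be an interpretable family of lattices in $\VF^n$. Let $X\sub Y\times\VF^n$ be interpretable, with each $X_y$ a coset of $\Lambda_y$ (respectively, of $\mm\Lambda_y$). Then $X\fun Y$ is a tower of type $(n,0)$ (respectively, $(0,n)$).
\end{lem}

\begin{proof}
Let $\pi:\VF^n\fun\VF^{n-1}$ forget the last coordinate, and let $\Lambda$ be a lattice. The module $\pi(\Lambda)$ is finitely generated and torsion-free, hence free, and so it is a lattice. Therefore $\Lambda\cap\ker\pi$ is a direct summand of $\Lambda$. It is of the form $\OO_\gamma$, and $\mm\Lambda\cap\ker\pi=\mm_\gamma$. So $X$ is a disc bundle of the required kind over its image in $Y\times\VF^{n-1}$. Conclude by induction on $n$.
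\end{proof}

Let $S_n$ be the set of lattices in $\VF^n$, and $T_n$ the set of pairs $(\Lambda,c)$ with $\Lambda\in S_n$ and $c\in\Lambda/\mm\Lambda$. The main theorem of \cite{HHM} is elimination of imaginaries in these sorts. Thus every interpretable set is a finite disjoint union of sets isomorphic to definable subsets of finite products of the sorts $\VF$, $S_n$, $T_n$.

\begin{nota}\label{flag}
Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\VF^n$, and $E_j$ the span of its first $j$ members. For $\Lambda\in S_n$, the intersection $\Lambda_j=\Lambda\cap E_j$ is a lattice in $E_j$. Its image under the $j$th coordinate is $\OO_{\gamma_j}$ for a unique $\gamma_j=\gamma_j(\Lambda)\in\Gamma$.
\end{nota}

\begin{prop}\label{chart}
Every interpretable set is a finite disjoint union of sets that admit charts.
\end{prop}

\begin{proof}
It is enough to find charts of $S_n$ and $T_n$. For $\Lambda\in S_n$ let
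\[
Q_j(\Lambda)=\{u\in\epsilon_j+E_{j-1}:\OO_{\gamma_j}u\sub\Lambda\}.
\]
By the definition of $\gamma_j$ this set is nonempty, and it is a coset of the lattice $\OO_{-\gamma_j}\Lambda_{j-1}$ of $E_{j-1}$. By Lemma~\ref{coset}, the set $X$ of tuples $(\Lambda,u_1,\dots,u_n)$ with $u_j\in Q_j(\Lambda)$ is a tower of type $(\binom n2,0)$ over $S_n$. For such a tuple, induction on $j$ gives $\Lambda_j=\bigoplus_{i\leq j}\OO_{\gamma_i}u_i$. Hence $(\Lambda,u)\mapsto(u,\gamma(\Lambda))$ is an isomorphism
\begin{equation}\label{snchart}
X\cong\VF^{\binom n2}\times\Gamma^n.
\end{equation}

For $T_n$, take the tuples $(\Lambda,c,u,w)$ with $(\Lambda,u)\in X$ and $w\in c$. They form a tower of type $(\binom n2,n)$ over $T_n$, and each is determined by $(u,w,\gamma(\Lambda))$.
\end{proof}

\section{Hrushovski--Kazhdan volumes}\label{hk}

\begin{nota}
Let $\RES$ be the category of definable subsets of powers of $\RV\cup\{\infty\}$ on which $\vrv$ takes finitely many values, with definable bijections as morphisms. Identify $\kk$ with $\kk^\times\cup\{\infty\}$, and put $\LL=[\kk]$. Set
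\[
\M=\Bigl(\K\RES\big/\bigl([\gamma^\sharp]-[\kk^\times]:\gamma\in\Gamma_0\bigr)\Bigr)[\LL^{-1}].
\]
If $K$ is algebraically closed with residue field $k$, this is $\K\Var_k[\LL^{-1}]$. If $K=\C((t))$, it is $\K^{\hat\mu}\Var_\C[\LL^{-1}]$; see \cite[\S~4.3]{HL}. Define the following units of $\M$:
\[
o_b=1,\qquad o_g=\LL^{-1},\qquad c_*=\LL\,o_*.
\]
\end{nota}

\begin{defn}
Let $V\sub\RV^N$ be an object of $\RES$, let $\Delta\sub\Gamma^l$ be definable, and put $U=V\times\Delta^\sharp$. A \emph{cell} with data $(V,\Delta,d)$ is a definable set $C\sub\VF^n$ together with an isomorphism
\[
C\cong\{(u,z)\in U\times(\VF^\times)^d:\rv(z)=f(u)\},
\]
where $f:U\fun\RV^d$ is definable and finite-to-one.
\end{defn}

A cell is a tower of type $(0,d)$ over $U$. It maps to $\Delta$, and the preimage of a definable $\Delta'\sub\Delta$ is a cell with data $(V,\Delta',d)$.

\begin{thm}[Hrushovski--Kazhdan]\label{HK}\
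\begin{enumerate}[\rm(1)]
\item Given polynomials $F_1,\dots,F_r$ over $K$, every definable subset of $\VF^n$ has a finite partition into cells on each of which the following holds. Each $F_i$ either vanishes identically, or vanishes nowhere, in which case $\rv F_i$ factors through $U$ and $\val F_i$ factors through $\Delta$.
\item There are ring homomorphisms $\Vol_*:\K\VF\fun\M$ such that, for a cell $C$ with data $(V,\Delta,d)$ and $\Delta\sub\Gamma^l$,
\[
\Vol_*(C)=o_*^d\,[V]\,(\LL-1)^l\,\chi_*(\Delta).
\]
\item For any tuple $x$ in $\VF$, a disc definable over $K(x)$ contains a point definable over $K(x)$.
\end{enumerate}
\end{thm}

Here are the references. A partition as in (1), with $U$ an arbitrary definable set in $\RV$ and with the $\rv F_i$ factoring through $U$, is given by \cite[\S~4]{HK} or \cite[Theorem~5.5]{Y1}. We may include those $\rv F_i$ that are not $\infty$ among the coordinates of $U$. By \cite[Lemmas~3.21, 3.25]{HK}, in the form of the bipolar decomposition of \cite[\S~5]{FY}, the set $U$ splits into pieces $U'\cong V\times\Delta^\sharp$, where the isomorphism induces a bijection $\vrv(U')\fun\Delta$. This gives (1). Statement (2) combines \cite[Theorems~8.8, 10.5]{HK}; the formula is spelled out in \cite[\S~4.1, \S~5]{FY}. Statement (3) is \cite[Lemma~4.17]{Y2}.

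\section{Interlude: Coordinates in the value group}\label{mixed}

\begin{lem}\label{exchange}
Let $X\sub\VF^n\times\Gamma^m$ be a mixed set. The function $\gamma\mapsto\Vol_*(X_\gamma)$ on $\Gamma_0^m$ is constructible, the function $x\mapsto\chi_*(X_x)$ on $\VF^n$ has finitely many values and definable level sets, and
\begin{equation}\label{two}
\int\Vol_*(X_\gamma)\,d\chi_*(\gamma)=\sum_{j\in\Z}j\,\Vol_*\{x\in\VF^n:\chi_*(X_x)=j\}.
\end{equation}
\end{lem}

\begin{proof}
Take polynomials for $X$ as in (Q1), and partition $\VF^n$ into cells as in Theorem~\ref{HK}(1). By additivity we may assume that $X\sub C\times\Gamma^m$ for one cell $C$, with data $(V,\Delta,d)$. Then $X$ is the preimage of a definable set $P\sub\Delta\times\Gamma^m$. Put $\mu=o_*^d[V](\LL-1)^l$. By Theorem~\ref{HK}(2), the preimage in $C$ of a definable $\Delta'\sub\Delta$ has volume $\mu\chi_*(\Delta')$.

In particular $\Vol_*(X_\gamma)=\mu\chi_*(P_\gamma)$. Also $X_x=P_\delta$, where $\delta\in\Delta$ is the image of $x$. The first two claims follow. By (\ref{gfub}), applied to the two projections of $P$, both sides of (\ref{two}) equal $\mu\chi_*(P)$.
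\end{proof}

Define $\Vol_*(X)$ to be the common value in (\ref{two}). It is additive, and by (\ref{gfub}) it is multiplicative. It agrees with the old volume when $m=0$ and with $\chi_*$ when $n=0$.

\begin{prop}\label{inv}
Isomorphic mixed sets have the same volume $\Vol_*$.
\end{prop}

\begin{proof}
An isomorphism that leaves the $\Gamma$-coordinates unchanged preserves the left side of (\ref{two}). One that leaves the $\VF$-coordinates unchanged preserves the right side.

Let $X\fun X'$ be any isomorphism. Its graph $G$ is a mixed set, with points $(x,x',\gamma,\gamma')$. Let $G_1$ be its image under the projection that forgets $x'$. The projections
\[
G\fun G_1\fun X
\]
are bijective. The first leaves the $\Gamma$-coordinates unchanged, and the second the $\VF$-coordinates. So $\Vol_*(G)=\Vol_*(X)$, and by symmetry $\Vol_*(G)=\Vol_*(X')$.
\end{proof}

\begin{lem}\label{tower}
If $X'\fun X$ is a tower of type $(p,q)$ over a mixed set, then $\Vol_*(X')=c_*^po_*^q\Vol_*(X)$.
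\end{lem}

\begin{proof}
It is enough to treat a disc bundle $X'\sub X\times\VF$. Using the left side of (\ref{two}), we may assume that $X\sub\VF^n$. Let $r(x)$ be the radius of $X'_x$. By Theorem~\ref{HK}(3) and compactness, the bundle has a definable section. After a translation we may therefore assume that all the discs contain $0$.

Let $H=[0,\infty)$ in the closed case and $H=(0,\infty)$ in the open case. The complement of the zero section is isomorphic to the mixed set
\[
\{(x,z,\alpha,\beta):x\in X,\ r(x)=\alpha,\ \val z=\alpha+\beta,\ \beta\in H\}.
\]
For each $\gamma\in\Gamma_0$, the set $\{z:\val z=\gamma\}$ is a cell of volume $o_*(\LL-1)$. Moreover $\int\Vol_*(r^{-1}(\alpha))\,d\chi_*(\alpha)=\Vol_*(X)$, by Proposition~\ref{inv} applied to the graph of $r$. Hence
\[
\Vol_*(X')=\bigl(1+o_*(\LL-1)\chi_*(H)\bigr)\Vol_*(X).
\]
By (\ref{half}), the factor is $c_*$ in the closed case and $o_*$ in the open case.
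\end{proof}

\section{Integrating interpretable sets}\label{integ}

\subsection{Construction of the volumes}

Recall that the ideal $\Id$ is generated by the elements $[X]-[\OO][Y]$ for closed disc bundles $X\fun Y$, and $[X]-[\mm][Y]$ for open ones.

\begin{thm}\label{ext}
There are ring homomorphisms $\Vol_*:\Keq\fun\M$ such that
\begin{equation}\label{defvol}
\Vol_*(Y)=c_*^{-p}o_*^{-q}\Vol_*(X)
\end{equation}
for every chart $X\fun Y$ of type $(p,q)$. They vanish on $\Id$, agree with the previous volumes on mixed sets, and satisfy $\Vol_*(V)=[V]$ for $V\in\RES$.
\end{thm}

\begin{proof}
Let $X\fun Y$ and $X'\fun Y$ be charts of types $(p,q)$ and $(p',q')$. Then $X\times_YX'$ is a tower of type $(p',q')$ over $X$ and a tower of type $(p,q)$ over $X'$. By Proposition~\ref{inv} and Lemma~\ref{tower},
\[
c_*^{p'}o_*^{q'}\Vol_*(X)=\Vol_*(X\times_YX')=c_*^po_*^q\Vol_*(X').
\]
So (\ref{defvol}) defines an isomorphism invariant of the sets that admit charts. Restricting a chart to the pieces of a partition shows that this invariant is additive. Taking products of charts shows that it is multiplicative.

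For a general $Y$, take a partition as in Proposition~\ref{chart} and add the volumes of the pieces. Two partitions have a common refinement, so the sum is well defined. This gives a ring homomorphism. A mixed set is a chart of itself, so its volume is unchanged.

Let $Y'\fun Y$ be a closed disc bundle and $X\fun Y$ a chart. Then $X\times_YY'$ is a chart of $Y'$ of the same type, and it is a closed disc bundle over $X$. Lemma~\ref{tower} gives $\Vol_*(Y')=c_*\Vol_*(Y)$. By additivity this holds for every $Y$, and in particular $\Vol_*(\OO)=c_*$. The open case is the same, so $\Vol_*$ vanishes on $\Id$.

For the last claim we may assume that $V\sub\RV^N$. Then $\rv^{-1}(V)$ is a chart of $V$ of type $(0,N)$. It is also a cell with $l=0$ and $d=N$, so its volume is $o_*^N[V]$.
\end{proof}

\begin{exam}\label{examples}
We have $\Vol_b(\VF)=\LL$ and $\Vol_g(\VF)=\LL^{-1}$. For nonzero $t\in K\cap\mm$, the quotient maps $\VF\fun\VF/\OO$ and $\mm\fun\mm/t\OO$ are closed disc bundles. Together with (\ref{snchart}), this gives the following values of $(\Vol_b,\Vol_g)$:
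\[
\VF/\OO\mapsto(1,\LL^{-1}),\qquad\mm/t\OO\mapsto(\LL^{-1},\LL^{-1}),\qquad S_n\mapsto\bigl(1,(-1)^n\LL^{-\binom n2}\bigr).
\]
\end{exam}

\subsection{The kernel}

\begin{thm}\label{iso}
The map $(\Vol_b,\Vol_g):\Keq/\Id\fun\M\times\M$ is an isomorphism.
\end{thm}

\begin{proof}
Let $R=\Keq/\Id$. In $R$ put $o=[\mm]$, $c=[\OO]$, $\LL=[\kk]$ and $e=-[(0,\infty)]$. By (\ref{kgamma}), $e$ is idempotent. The residue map $\OO\fun\kk$ is an open disc bundle, so $c=\LL o$.

For a definable function $r:Y\fun\Gamma$, the set of pairs $(y,z)$ with $\val z=r(y)$ is the difference of a closed and an open disc bundle over $Y$. Thus
\begin{equation}\label{annulus}
[\{(y,z)\in Y\times\VF:\val z=r(y)\}]=(c-o)[Y].
\end{equation}
For $Y=(0,\infty)$ this reads $o-1=-e(c-o)$. Multiplying by $1-e$ and by $e$ gives $(1-e)o=1-e$ and $ec=e$. Hence
\[
o\,(1-e+e\LL)=1,
\]
and $o$ is invertible. The disc bundle $\mm\fun\mm/t\OO$ gives $o=\LL o\,[\mm/t\OO]$, so $\LL$ is invertible too.

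Let $P\sub\Gamma^l\times\Gamma^m$ be definable, and let $P'$ be its preimage in $\RV^l\times\Gamma^m$. The preimage of $P$ in $(\VF^\times)^l\times\Gamma^m$ is a tower of type $(0,l)$ over $P'$. By (\ref{annulus}), its class is $(c-o)^l[P]$. Dividing by $o^l$, we obtain
\begin{equation}\label{sharp}
[P']=(\LL-1)^l[P].
\end{equation}
In particular $[\gamma^\sharp]=[\kk^\times]$ for $\gamma\in\Gamma_0$. So the inclusion of $\RES$ into the interpretable sets induces a ring homomorphism
\[
\iota:\M[e]/(e^2-e)\fun R.
\]

We claim that $\iota$ is surjective. Its image contains $o^{-1}=1-e+e\LL$ and $o=1-e+e\LL^{-1}$, and therefore also $c^{\pm1}$. By Proposition~\ref{chart}, it is enough to show that it contains the class of each mixed set $X$. As in the proof of Lemma~\ref{exchange}, we may assume that $X$ is the preimage in $C\times\Gamma^m$ of a set $P\sub\Delta\times\Gamma^m$, for a cell $C$ with data $(V,\Delta,d)$. Then $X$ is a tower of type $(0,d)$ over $V\times P'$. By (\ref{sharp}),
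\[
[X]=o^d[V](\LL-1)^l[P],
\]
and $[P]\in\Z+\Z e$ by (\ref{kgamma}). This proves the claim.

Finally, $(\Vol_b,\Vol_g)\circ\iota$ is the diagonal map on $\M$ and sends $e$ to $(0,1)$. It is thus an isomorphism onto $\M\times\M$. Since $\iota$ is surjective, both maps are isomorphisms.
\end{proof}

\begin{rem}
On sets in $\VF$, the volume $\Vol_b$ can be defined without inverting $\LL$. The proof shows that this is impossible for interpretable sets: $\LL$ is a unit in the target of every ring homomorphism that vanishes on $\Id$.
\end{rem}

\section{Euler characteristics}\label{euler}

In this section $K$ is algebraically closed. Let $\eu$ be the compactly supported Euler characteristic of constructible sets in $\kk$. Since the residue characteristic is zero, $\eu$ is constructible in families and satisfies the Fubini theorem. It induces a homomorphism $\M\fun\Z$ with $\eu(\LL)=1$. A definable subset of $\gamma^\sharp$, for $\gamma\in\Gamma^N$, becomes a constructible subset of $(\kk^\times)^N$ after division by any point of $\gamma^\sharp$, so $\eu$ applies to it as well.

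For an interpretable set $Y$ put
\[
\chi_*(Y)=\eu(\Vol_*(Y)).
\]
This extends the earlier meaning of $\chi_*$. It does not change when $K$ is enlarged, since charts and cell decompositions remain such. So $\chi_*(Y)$ makes sense for every set interpretable with parameters from $\UU$. By Theorem~\ref{ext},
\begin{equation}\label{chitower}
\chi_*(X)=\chi_*(Y)\quad\text{for every tower }X\fun Y.
\end{equation}

\subsection{Fubini theorem}

\begin{ter}
A \emph{residual} set is a subset $W\sub\RV^N\times\Gamma^m$ definable with parameters. For $\delta\in\Gamma^{N+m}$, the \emph{slice} $W^\delta$ is its fiber over $\delta$ under the map $(u,\gamma)\mapsto(\vrv u,\gamma)$.
\end{ter}

\begin{lem}\label{slices}
If $W$ varies in a definable family of residual sets, then $\eu(W^\delta)$ takes finitely many values and is a definable function of $\delta$ and of the parameter. Moreover,
\[
\chi_*(W)=\int\eu(W^\delta)\,d\chi_*(\delta).
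\]
\end{lem}

\begin{proof}
Introduce as a further parameter a point $s\in\RV^N$ lying over the first $N$ coordinates of $\delta$. The sets $s^{-1}W^\delta$ form a definable family of subsets of $(\kk^\times)^N$. By (Q3) and compactness, they belong to one constructible family. So their Euler characteristics take finitely many values and are definable. They do not depend on $s$, which gives the first claim.

For the formula, enlarge $K$ so that $W$ is definable. The mixed set
\[
\{(x,\val x,\gamma):(\rv x,\gamma)\in W\}
\]
is a tower over $W$. Its fiber over $\delta$ is a tower over $W^\delta$. Now use (\ref{chitower}), the left side of (\ref{two}), and the last claim of Theorem~\ref{ext}.
\end{proof}

\begin{thm}\label{fubini}
Let $f:Y\fun Z$ be a definable map of interpretable sets. Then the sets $Z_j=\{z\in Z:\chi_*(Y_z)=j\}$ are definable, all but finitely many are empty, and
\[
\chi_*(Y)=\sum_{j\in\Z}j\,\chi_*(Z_j).
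\]
\end{thm}

\begin{proof}
It is enough to prove the assertion on the pieces of finite partitions of $Y$ and $Z$. By (\ref{chitower}), its truth is unaffected by either of the following operations, or by their inverses:
\begin{itemize}
\item replacing $Y$ with a tower over $Y$;
\item pulling $f$ back along a tower over $Z$.
\end{itemize}
We use them to reduce to residual sets.

First pull back along charts of $Z$, then replace $Y$ with charts, and finally replace $Y$ with the graph of $f$. We may thus assume that
\[
Z\sub\VF^n\times\Gamma^m,\qquad Y\sub Z\times\VF^{n'}\times\Gamma^{m'},
\]
and that $f$ is the projection.

Let $F_i(x,x')$ be polynomials for $Y$ as in (Q1). For each $x\in\VF^n$, apply Theorem~\ref{HK}(1) over the field $K(x)$ to $\VF^{n'}$ and the polynomials $F_i(x,\cdot)$. By compactness, the resulting partitions and isomorphisms can be chosen piecewise uniformly in $x$. So $\VF^{n+n'}$ has a finite partition in which each piece is a tower, compatibly with the projection to $\VF^n$, over a definable subset of some $\VF^n\times\RV^{N'}$ through which all the $\rv F_i$ factor. Correspondingly, $Y$ is piecewise a tower over a subset of $Z\times\RV^{N'}\times\Gamma^{m'}$. We may replace $Y$ with such a subset.

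By (Q2), both $Y$ and $Z$ now depend on $x\in\VF^n$ only through $\rv G_i(x)$, for finitely many polynomials $G_i$. Apply Theorem~\ref{HK}(1) to $\VF^n$ and these polynomials. Over each cell $C$, the map $f$ is the pullback, along the tower induced by $C\fun U$, of a coordinate projection between residual sets. We are reduced to the case
\[
Z\sub\RV^N\times\Gamma^m,\qquad Y\sub Z\times\RV^{N'}\times\Gamma^{m'}.
\]

For $z\in Z$ and $\delta'\in\Gamma^{N'+m'}$ put $\phi(z,\delta')=\eu((Y_z)^{\delta'})$. By Lemma~\ref{slices}, $\phi$ is definable with finitely many values, and
\[
\chi_*(Y_z)=\int\phi(z,\delta')\,d\chi_*(\delta').
\]
Since $\Gamma$ is stably embedded and $\chi_*$ is definable in families of subsets of its powers, the claims about the sets $Z_j$ follow.

Fix $\delta\in\Gamma^{N+m}$. The Fubini theorem for constructible sets gives
\[
\eu(Y^{(\delta,\delta')})=\int_{Z^\delta}\phi(z,\delta')\,d\eu(z).
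\]
By (Q3), the restriction of $\phi$ to $Z^\delta\times\Gamma^{N'+m'}$ is an integer combination of indicator functions of products. So the integrations over $z\in Z^\delta$ and over $\delta'$ commute, and
\[
\int\eu(Y^{(\delta,\delta')})\,d\chi_*(\delta')=\int_{Z^\delta}\chi_*(Y_z)\,d\eu(z)=\sum_jj\,\eu((Z_j)^\delta).
\]
Integrating over $\delta$, and using (\ref{gfub}) and Lemma~\ref{slices}, we obtain the formula.
\end{proof}

\subsection{Classification}

An \emph{Euler characteristic} on the interpretable sets of $K$, with values in a commutative ring $A$, is a ring homomorphism $\chi:\Keq\fun A$. It is \emph{strong} if $\chi(Y)=r\chi(Z)$ for every definable map $Y\fun Z$ whose fibers over the $K$-points of $Z$ all have Euler characteristic $r$.

\begin{thm}\label{strong}
The strong Euler characteristics with values in $A$ are exactly the maps
\[
(1-\varepsilon)\chi_b+\varepsilon\chi_g,\qquad\varepsilon\in A,\quad\varepsilon^2=\varepsilon.
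\]
In particular, those with values in $\Z$ are $\chi_b$ and $\chi_g$.
\end{thm}

\begin{proof}
Let $\chi$ be of this form, and let $Y\fun Z$ be definable. By Theorem~\ref{fubini}, we may partition $Z$ into finitely many nonempty definable sets on which both $\chi_b(Y_z)$ and $\chi_g(Y_z)$ are constant. Each piece has a $K$-point, since $K$ is a model. The formula of Theorem~\ref{fubini} on each piece shows that $\chi$ is strong.

Conversely, let $\chi$ be strong. Every closed disc over $K$ is isomorphic to $\OO$, and every open disc to $\mm$. So $\chi$ vanishes on $\Id$. By the proof of Theorem~\ref{iso}, it is determined by the idempotent $\varepsilon=-\chi((0,\infty))$ and by its values on constructible sets in $\kk$.

Squaring on $\kk^\times$ gives $\chi(\kk^\times)=2\chi(\kk^\times)$, whence $\chi(\kk)=1$. Thus $\chi$ and $\eu$ agree on the finite and cofinite subsets of $\kk$. Given a constructible subset of $\kk^n$, project it to $\kk^{n-1}$ and partition the base according to $\eu$ of the fibers. Induction on $n$ then shows that $\chi$ and $\eu$ agree on all constructible sets. Hence $\chi=(1-\varepsilon)\chi_b+\varepsilon\chi_g$.
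\end{proof}

\begin{rem}\label{charp}
In residue characteristic $p>0$ there is no strong Euler characteristic with values in $\Z$. The map $x\mapsto x^p-x$ forces $\chi(\kk)=0$, whereas $x\mapsto x^\ell$, for a prime $\ell\neq p$, forces $\chi(\kk)=1$.
\end{rem}

The counting arguments that Strzebo\'nski \cite{St} used for $o$-minimal groups now apply.

\begin{cor}
Let $Y$ be an interpretable set and $p$ a prime.
\begin{enumerate}[\rm(1)]
\item The set $Y$ is not isomorphic to the complement in $Y$ of a nonempty finite set.
\item If a finite $p$-group $H$ acts on $Y$ by definable bijections, then $\chi_*(Y^H)\equiv\chi_*(Y)\pmod p$. In particular, every such action on $S_n$ or on $\VF/\OO$ has a fixed point.
\item If $G$ is an interpretable group and $p$ divides $\chi_*(G)$, then $G$ has an element of order $p$.
\end{enumerate}
\end{cor}

\begin{proof}
The first claim follows from additivity. For the second, apply Theorem~\ref{fubini} to $Y\fun Y/H$ and use Example~\ref{examples}. For the third, let $\Z/p$ act cyclically on $\{g\in G^p:g_1\cdots g_p=1\}\cong G^{p-1}$. By (2), $p$ divides the Euler characteristic of $\{g\in G:g^p=1\}$, so this set is not a singleton.
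\end{proof}

\section{Zeta functions of lattices}\label{zeta}

Now let $K=\C((t))$ and $K_m=\C((t^{1/m}))$. We forget the $\hat\mu$-actions, so that volumes lie in $\M_0=\K\Var_\C[\LL^{-1}]$.

\begin{ter}
A power series in $T$ over an $\M_0$-algebra is \emph{regular at infinity} if it equals $P/Q$, where $Q$ is a product of factors $1-\LL^aT^b$ with $a\in\Z$, $b\geq1$, and $P$ is a polynomial with $\deg P\leq\deg Q$. Its limit as $T\to\infty$ is the ratio of the coefficients of $T^{\deg Q}$ in $P$ and $Q$. Neither notion is affected by a substitution $T\mapsto\LL^aT$.
\end{ter}

\begin{thm}[Forey--Yin]\label{FY}
Let $D\geq0$ be an integer and $A\sub\OO^r$ a definable union of cosets of $(\mm_D)^r$. The image $A[m]$ of $A\cap K_m^r$ in $(\C[t^{1/m}]/t^{D+1/m})^r$ is constructible. The series
\[
\sum_{m\geq1}[A[m]]\,\LL^{-mDr}\,T^m
\]
is regular at infinity, with limit $-\Vol_b(A)$.
\end{thm}

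This is proved in \cite[\S~8]{FY} by means of the bounded integral, which completes an argument of \cite{HL}. The final theorem there concerns the nonarchimedean Milnor fiber, but its proof covers every such $A$.

Fix an integer $N\geq0$, and let $Y\sub S_n$ be a definable set of lattices $\Lambda$ with $t^N\OO^n\sub\Lambda\sub\OO^n$. Let $Y_m$ be the set of those members of $Y$ that have a basis in $K_m^n$. Each of them corresponds to a subspace of the finite-dimensional complex vector space $(\C[t^{1/m}]/t^N)^n$, so $Y_m$ lies in a finite union of Grassmannians. For example, if $Y$ is defined by stability under a matrix over $K$, then $Y_m$ is a truncated affine Springer fiber over $K_m$.

\begin{thm}\label{lattices}
Each $Y_m$ is constructible. Over $\M_0[(\LL-1)^{-1}]$, the series $Z_Y(T)=\sum_{m\geq1}[Y_m]T^m$ is regular at infinity, and
\[
\Vol_b(Y)=-\lim_{T\to\infty}Z_Y(T).
\]
\end{thm}

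\begin{proof}
We use Notation~\ref{flag}. Put $M=n(n+1)/2$, $D=NM$, and $\sigma(\Lambda)=\sum_j(n-j+1)\gamma_j$. For $\Lambda\in Y$ we have $0\leq\gamma_j\leq N$, and hence $0\leq\sigma(\Lambda)\leq D$.

Let $A\sub\OO^{M+1}$ consist of the pairs $(g,z)$ such that $g$ is an upper triangular matrix whose columns form a basis of some $\Lambda\in Y$, and $\val z>D-\sigma(\Lambda)$. Changing the entries of $g$ on and above the diagonal by elements of $\mm_D$ changes its columns by elements of $\mm\Lambda$, and so does not change $\Lambda$. Thus Theorem~\ref{FY} applies to $A$.

Consider the map $A\fun Y$. The $j$th column of $g$ is an arbitrary element of $\Lambda_j$ whose $j$th entry has valuation exactly $\gamma_j$. Once that entry is chosen, the column ranges over a coset of $\Lambda_{j-1}$. By (\ref{annulus}), Lemma~\ref{coset} and Theorem~\ref{ext},
\begin{equation}\label{volA}
\Vol_b(A)=\kappa\Vol_b(Y),\qquad\kappa=(\LL-1)^n\LL^{M-n}.
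\end{equation}

Every lattice in $Y_m$ has an upper triangular basis over $K_m$. So $Y_m$ is the image of $A[m]$ under the constructible map that sends $(g,z)$ to the module spanned by the columns of $g$. In particular $Y_m$ is constructible.

Partition $Y_m$ according to the value of $(\gamma_1,\dots,\gamma_n)$, and fix one piece. Over a point $\Lambda$ of it, the truncated $j$th column ranges over the complement of a hyperplane in the vector space
\[
(\Lambda_j\cap K_m^j)\big/\bigl(t^{D+1/m}\C[[t^{1/m}]]\bigr)^j,
\]
which has dimension $\sum_{i\leq j}(m(D-\gamma_i)+1)$. The truncation of $z$ ranges over a vector space of dimension $m\sigma(\Lambda)$. These dimensions add up to $M(mD+1)$, independently of the piece. After a further stratification, the vector spaces and hyperplanes form trivial vector bundles and subbundles. Hence
\[
[A[m]]=(1-\LL^{-1})^n\LL^{M(mD+1)}[Y_m]=\kappa\,\LL^{mDM}[Y_m].
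\]
The series of Theorem~\ref{FY}, with $r=M+1$, is therefore $\kappa Z_Y(\LL^{-D}T)$. Since $\kappa$ is invertible in $\M_0[(\LL-1)^{-1}]$, the result follows from (\ref{volA}).
\end{proof}

\begin{rem}
For $n=1$ we have $S_1=\Gamma$, and the theorem is the classical fact that the constant term of the Ehrhart quasi-polynomial of a bounded definable subset of $\Gamma$ is its Euler characteristic. For $n=2$, identify $\mm/t\OO$ with the set of lattices spanned by $(t,0)$ and $(x,1)$, where $x\in\mm$. Then $[Y_m]=\LL^{m-1}$ and $Z_Y(T)=T/(1-\LL T)$, which recovers the volume $\LL^{-1}$ of Example~\ref{examples}.
\end{rem}

\end{document}
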